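\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsthm, amssymb, mathtools}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dz}[1]{\frac{d#1}{2\pi\ii}}
\newcommand{\disteq}{\overset{d}{=}}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

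\title{Exact distributions of the Airy sheet at non-crossing points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Shift invariance identifies the joint law of last passage values whose paths are forced to cross. We solve the opposite case for the Airy sheet $\cS$. For any $x_1<\dots<x_d$ and $y_1<\dots<y_d$, we express the joint distribution of $\cS(x_1,y_1),\dots,\cS(x_d,y_d)$ through integrals of explicit Fredholm determinants. Together with shift invariance, this gives the two-point distribution of the Airy sheet at every pair of points. The proof combines the quadrangle inequality with an exact formula for the joint law of Brownian last passage percolation and any number of its competition interfaces.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

The Airy sheet $\cS(x,y)$ was constructed by Dauvergne, Ortmann and Vir\'ag \cite{DOV}. It is the scaling limit of last passage percolation (LPP) when both endpoints of the path vary, for the Brownian model \cite{DOV} as well as the geometric and exponential models \cite{DV}. With one endpoint fixed it is the Airy$_2$ process minus a parabola, whose distributions are Fredholm determinants \cite{PS}. The KPZ fixed point formula of Matetski, Quastel and Remenik \cite{MQR} gives the probability of any event of the \emph{product form}
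\begin{equation}\label{eq:product}
\{f_i+\cS(x_i,y_j)+g_j\le 0\ \text{ for all } i,j\}.
\end{equation}
As pointed out in \cite{MQR}, this does not give the joint distribution of even two values $\cS(x_1,y_1)$ and $\cS(x_2,y_2)$, because \eqref{eq:product} also constrains $\cS(x_1,y_2)$ and $\cS(x_2,y_1)$.

Half of this problem was solved by the shift invariance of Borodin, Gorin and Wheeler \cite{BGW}, developed further by Galashin \cite{Gal} and Dauvergne \cite{Dau}. If $x_1\le\dots\le x_d$ and $y_1\ge\dots\ge y_d$, so that the paths must cross, then
\begin{equation}\label{eq:crossing}
\bigl(\cS(x_a,y_a)\bigr)_{a=1}^d\disteq\bigl(\cS(0,y_a-x_a)\bigr)_{a=1}^d,
\end{equation}
and the right side is a marginal of the parabolic Airy$_2$ process. Such invariances have since been found in half-space, by He \cite{He} for vertex models and by Lou \cite{Lou} for LPP and the log-gamma polymer. In these results, boxes that are moved relative to each other either cross or are disjoint. The theory does not reach paths that run side by side through a common region, where their geodesics may or may not coalesce.

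That case is the subject of this paper. The nearest earlier results are of a different kind. Bufetov and Korotkikh \cite{BK} found $q$-moment formulas for colored vertex models that allow either order of the endpoints. There are formulas for several times with a single initial condition \cite{JR,Liu1}, and for one point on a geodesic \cite{MFQR,Liu2}. Dauvergne and Zhang \cite{DZ} characterized the directed landscape, and hence the sheet, through its KPZ fixed point marginals. To our knowledge, no formula has been available for the joint law of two values of $\cS$ in the non-crossing order.

Our starting point is the determinantal transition density of Warren \cite{War}, which is the Brownian version of Sch\"utz's formula \cite{Sch}. We add competition interfaces to it. These play the role of second class particles \cite{FP}, and the idea of giving each one an extra contour variable comes from the nested Bethe ansatz for multi-species exclusion processes; see \cite{TW,dGMW}. The kernels that we reach are modifications of the hitting kernels of \cite{MQR,NQR}, written as contour integrals.

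\subsection{Setup and notation}

We normalize $\cS$ as in \cite{DOV}, so that $\cS(x,y)+(x-y)^2$ has the GUE Tracy--Widom law. We use the following facts from \cite[Lemmas~9.1 and~10.2]{DOV}. The law of the field $\cS(x,y)+(x-y)^2$ is invariant under all translations of $\R^2$ and under $(x,y)\mapsto(-x,-y)$. Almost surely, $\cS$ satisfies the \emph{quadrangle inequality}
\begin{equation}\label{eq:quad}
\cS(x,y')+\cS(x',y)\le \cS(x,y)+\cS(x',y')\qquad\text{for } x<x',\ y<y'.
\end{equation}

We write $(\sigma)$ for the line $\sigma+\ii\R$, oriented upward. For a kernel $K$ on a contour $\Gamma$, the Fredholm determinant is the series
\[
\det(I-K)_\Gamma=\sum_{l\ge0}\frac{(-1)^l}{l!}\int_{\Gamma^l}\det[K(\xi_i,\xi_j)]_{i,j=1}^l\prod_{i=1}^l\dz{\xi_i}.
\]

\subsection{Main results}

We begin with two points. For $\alpha>0$ and $\gamma\in\R$, put
\[
G_{\alpha,\gamma}(z)=\frac12\erfc\Bigl(\frac{\gamma+2\alpha z}{2\sqrt\alpha}\Bigr),\qquad
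H_{\alpha,\gamma}(\xi,k)=\frac{1}{k-\xi}\Bigl[G_{\alpha,\gamma}(\xi)+\frac{(u-k)\,e^{\alpha k^2+\gamma k}}{(u-\xi)\,e^{\alpha\xi^2+\gamma\xi}}\bigl(1-G_{\alpha,\gamma}(k)\bigr)\Bigr],
\]
where $u$ is a complex parameter.

\begin{theorem}\label{thm:two}
Let $\alpha,\beta>0$ and $\lambda_1,\lambda_2\in\R$. Put $\sigma=1+\alpha+\beta$ and $W(z)=e^{z^3/3-cz}$, and define
\begin{align*}
K_{c,u}(\xi,\xi')&=\int_{(\sigma)}\frac{W(k)}{W(\xi)}\,\frac{u-\xi}{u-k}\,H_{\alpha,c-\lambda_2}(\xi,k)\,H_{\beta,c-\lambda_1}(\xi',k)\,\dz k,\\
Q_{c,u}(\xi,\xi')&=\frac{W(u)}{W(\xi)}\,\frac{G_{\alpha,c-\lambda_2}(\xi)\,G_{\beta,c-\lambda_1}(\xi')}{u-\xi'}.
\end{align*}
Then
\[
\PP\bigl(\cS(0,-\beta)\le\lambda_1,\ \cS(\alpha,0)\le\lambda_2\bigr)
=\int_\R dc\int_{(\sigma+1)}\Bigl[\det(I-K_{c,u}+Q_{c,u})_{(-\sigma)}-\det(I-K_{c,u})_{(-\sigma)}\Bigr]\dz u .
\]
The inner integral is the density of $\cS(0,0)$ at $c$ on the event on the left.
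\end{theorem}

By translation invariance, every pair with $x_1<x_2$ and $y_1<y_2$ reduces to this one, with $\alpha=x_2-x_1$ and $\beta=y_2-y_1$. Every other pair is covered by \eqref{eq:crossing}, after relabeling. So the two-point distribution of the Airy sheet is now explicit in all cases.

The next theorem treats any number of points. The function $\rho$ in it is a finite sum of contour integrals of Fredholm determinants and their derivatives. It is defined in \eqref{eq:rho}, here with one source and one sink in each group.

\begin{theorem}\label{thm:many}
Let $d\ge2$, $x_1<\dots<x_d$, $y_1<\dots<y_d$ and $\lambda\in\R^d$. Then, with $c=(0,c_2,\dots,c_d)$,
\[
\PP\bigl(\cS(x_a,y_a)\le\lambda_a\ \text{ for } 1\le a\le d\bigr)=\int_{\R^{d-1}}\rho(c,-\lambda-c)\,dc_2\cdots dc_d .
\]
\end{theorem}

For example, this gives all finite-dimensional distributions of the stationary process $x\mapsto\cS(x,x)$.

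Both statements are special cases of Theorem~\ref{thm:main}, in which each point is replaced by a weighted group of sources and sinks. That theorem gives the joint law of $d$ KPZ fixed points driven by the same noise. Each one starts from finitely many narrow wedges and is observed at finitely many points, and the initial supports and the observation points are in the same left-to-right order.

\begin{remark}
We do not obtain every finite-dimensional distribution of $\cS$. A general family containing both crossing and non-crossing pairs is covered neither by \eqref{eq:crossing} nor by our results. We also do not treat paths that interact with a half-space boundary.
\end{remark}

\subsection{Idea of proof}

Write $\cS_{ab}=\cS(x_a,y_b)$ and take $d=2$. We split the event $\{\cS_{11}\le\lambda_1,\ \cS_{22}\le\lambda_2\}$ according to the value $c$ of $\cS_{12}$. By \eqref{eq:quad}, the fourth value then satisfies $\cS_{21}\le\lambda_1+\lambda_2-c$ automatically. The four thresholds $\lambda_1$, $\lambda_2$, $c$ and $\lambda_1+\lambda_2-c$ are of the product form \eqref{eq:product}. We therefore need the density of a product-form event in which the constraint from the left source to the right sink is the tight one.

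Differentiating the KPZ fixed point formula locates either the source or the sink of a tight constraint, but not both. The missing information is the position of the competition interface between the two sources. We show that the interface can be tracked exactly in Brownian LPP, by multiplying some rows and columns of Warren's determinant by $(1-k/u)^{\pm1}$ and taking residues in $u$.

For general $d$ we need $d-1$ interfaces. They coalesce when they meet, and as a result their variables $u$ interact only through antisymmetrization. The resulting determinants can be turned into Fredholm determinants, whose asymptotics are elementary.

\subsection{Organization of the text}

Section~\ref{sec:prelim} contains the exact formulas for Brownian LPP with interfaces. In Section~\ref{sec:main} we take their scaling limit and prove the main theorems. Appendix~\ref{app} proves the algebraic identity that produces the Fredholm determinants.

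\section{Preliminary results}\label{sec:prelim}

\subsection{Brownian LPP and its competition interfaces}

Let $B_1,\dots,B_n$ be independent standard Brownian motions. For $i\le j$, the last passage value from line $i$ at time $0$ to line $j$ at time $t$ is
\[
L_t(i,j)=\max_{0=s_{i-1}\le s_i\le\dots\le s_j=t}\ \sum_{l=i}^j\bigl(B_l(s_l)-B_l(s_{l-1})\bigr).
\]
Let $\mathbb W=\{h\in\R^n:h_1\le\dots\le h_n\}$. Given $h\in\mathbb W$, put $X_j(t)=\max_{l\le j}(h_l+L_t(l,j))$. Then
\begin{equation}\label{eq:skor}
X_{j+1}(t)-B_{j+1}(t)=\max\Bigl\{h_{j+1},\ \max_{s\le t}\bigl(X_j(s)-B_{j+1}(s)\bigr)\Bigr\}.
\end{equation}
Thus $X(t)\in\mathbb W$ and $dX_j=dB_j+d\ell_j$. Here $\ell_1=0$, and $\ell_{j+1}$ is continuous, nondecreasing, and grows only when $X_j=X_{j+1}$. For $t>0$ the vector $X(t)$ has a density \cite{War}.

Let $X^i_j$ be defined like $X_j$, using only the starting lines $l\le i$. The \emph{competition interface} started at $i$ is
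\[
Z_i(t)=\max\{j: X^i_j(t)=X_j(t)\}.
\]
Clearly $Z_i\ge i$ and $Z_1\le\dots\le Z_n$.

\begin{lemma}\label{lem:interface}
Fix $i$. Let $T_i=0$ and $T_{j+1}=\inf\{s\ge T_j:X_j(s)=X_{j+1}(s)\}$ for $i\le j<n$. For $j\ge i$, we have $X^i_j(t)=X_j(t)$ if and only if $t\ge T_j$.
\end{lemma}

\begin{proof}
The case $j=i$ is trivial. Assume the claim for $j$. The process $X^i_{j+1}$ satisfies \eqref{eq:skor} with $X_j$ replaced by $X^i_j$ and with $h_{j+1}$ omitted.

At time $T_{j+1}$ we have $X^i_{j+1}\ge X^i_j=X_j=X_{j+1}$, so $X^i_{j+1}=X_{j+1}$. Afterwards both are reflected off the same path, so they stay equal.

Conversely, suppose that $X^i_{j+1}(t)=X_{j+1}(t)$, and let $s\le t$ attain the maximum that defines $X^i_{j+1}(t)$. Then
\[
X^i_j(s)-B_{j+1}(s)=X_{j+1}(t)-B_{j+1}(t)\ge X_{j+1}(s)-B_{j+1}(s).
\]
Hence $X^i_j(s)=X_j(s)=X_{j+1}(s)$. This gives $s\ge T_j$, and so $T_{j+1}\le s\le t$.
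\end{proof}

So $Z_i(t)\ge j$ exactly when $X_j(t)$ is attained from a starting line at most $i$. An interface at $j$ moves to $j+1$ as soon as $X_j=X_{j+1}$, and interfaces that meet stay together.

\subsection{The joint law of the interfaces}

For $\pi\in S_n$ and distinct nonzero $k_1,\dots,k_n$, define
\begin{gather*}
R_{i,m}(u)=\frac{\prod_{l>i}(1-k_{\pi(l)}/u)}{\prod_{j>m}(1-k_j/u)},\\
\chi(i,z)=\sum_{j=1}^n\Res_{u=k_j}\frac{R_{i,z-1}(u)}{u},\qquad
\psi(i,m)=\sum_{j=1}^n\Res_{u=k_j}R_{i,m}(u).
\end{gather*}
The dependence on $\pi$ and $k$ is suppressed. Both $\chi$ and $\psi$ are Laurent polynomials in $k$, since they can be computed from the residues at $0$ and $\infty$. From $R_{i,z-1}-R_{i,z}=k_zR_{i,z-1}/u$ we get
\begin{equation}\label{eq:telescope}
k_z\,\chi(i,z)=\psi(i,z-1)-\psi(i,z),\qquad \psi(i,n)=0.
\end{equation}

For a family $\Phi=(\Phi_\pi)_{\pi\in S_n}$ of Laurent polynomials, put
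\begin{align*}
\mathcal D\Phi&=\sum_{\pi\in S_n}\sgn(\pi)\,\Phi_\pi(k)\prod_{i=1}^nk_{\pi(i)}^{-i}e^{-k_{\pi(i)}h_i},\\
q_t[\Phi](h,w)&=\int_{(1)^n}\mathcal D\Phi\,\prod_{j=1}^nk_j^{\,j}\,e^{tk_j^2/2+k_jw_j}\dz{k_j}.
\end{align*}
The function $q_t[1]$ is Warren's transition density. For $\mathbf i=(i_1,\dots,i_r)$ we have
\begin{equation}\label{eq:Delta}
\mathcal D\Bigl[\prod_{s=1}^rR_{i_s,m_s}(u_s)\Bigr]=\frac{\Delta_{\mathbf i}(k;u)}{\prod_s\prod_{j>m_s}(1-k_j/u_s)},
\end{equation}
where
\[
\Delta_{\mathbf i}(k;u)=\det\Bigl[k_j^{-i}e^{-k_jh_i}\prod_{s:\,i_s<i}\Bigl(1-\frac{k_j}{u_s}\Bigr)\Bigr]_{i,j=1}^n.
\]

\begin{proposition}\label{prop:law}
Let $r\ge0$, $t>0$, $h\in\mathbb W$ and $\mathbf i,\mathbf z\in\{1,\dots,n\}^r$. For every smooth $\phi$ with compact support in the interior of $\mathbb W$,
\[
\EE\Bigl[\phi(X(t))\det\bigl[\one\{Z_{i_a}(t)\ge z_b\}\bigr]_{a,b=1}^r\Bigr]
=\int\phi(w)\,q_t\Bigl[\det[\chi(i_a,z_b)]_{a,b=1}^r\Bigr](h,w)\,dw .
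\]
\end{proposition}

\begin{proof}
Call the right side $U(t,h,\mathbf i)$. The transform $\int\phi(w)e^{k\cdot w}dw$ decays rapidly on vertical lines. So $U$ is smooth in $(t,h)\in[0,\infty)\times\R^n$, it and its derivatives grow at most exponentially in $h$, and it solves the heat equation. It is antisymmetric in $\mathbf i$.

\emph{Boundary conditions.} Suppose that $h_l=h_{l+1}$. If no $i_s$ equals $l$, then differentiating in $h_{l+1}$ turns row $l+1$ of $\Delta_{\mathbf i}$ into the negative of row $l$. If exactly one $i_s$ equals $l$, then replacing $i_s$ by $l+1$ adds $u_s^{-1}$ times row $l$ to row $l+1$ and changes nothing else. By \eqref{eq:Delta}, on $\{h_l=h_{l+1}\}$ we therefore have
\begin{align}
\partial_{h_{l+1}}U(t,h,\mathbf i)&=0&&\text{if no $i_s$ equals $l$},\label{eq:bc1}\\
U(t,h,\mathbf i)&=U(t,h,\mathbf i+e_s)&&\text{if $i_s=l$ and no other coordinate equals $l$}.\label{eq:bc2}
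\end{align}

\emph{Initial condition.} We claim that for $h\in\mathbb W$,
\begin{equation}\label{eq:initial}
U(0,h,\mathbf i)=\phi(h)\det[\one\{i_a\ge z_b\}].
\end{equation}
Take first $\pi=\mathrm{id}$. If $i<z$, then $R_{i,z-1}$ has no pole at any $k_j$. If $i\ge z$, then $R_{i,z-1}$ vanishes at $0$ and equals $1$ at $\infty$. So $\chi(i,z)=\one\{i\ge z\}$, and the identity permutation contributes the right side of \eqref{eq:initial}.

Now fix $\pi\ne\mathrm{id}$ and expand $\det[\chi(i_a,z_b)]\prod_ik_{\pi(i)}^{\pi(i)-i}$ into monomials $\prod_jk_j^{p_j}$. At $t=0$, the factor $k_j^{p_j}$ differentiates $\phi$ in its $j$th variable if $p_j\ge0$, and integrates it from the right if $p_j<0$. So a monomial contributes zero unless the support of $\phi$ contains a point $w$ with
\begin{equation}\label{eq:support}
w_{\pi(i)}\ge h_i\ \text{ for all $i$, with equality whenever } p_{\pi(i)}\ge0.
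\end{equation}
Let $j$ be the largest index moved by $\pi$, and let $i=\pi^{-1}(j)$. Then $i<j$ and $\pi(j)<j$. We show that $p_j\ge0$ in every monomial. Then \eqref{eq:support} would give $w_j=h_i\le h_j\le w_{\pi(j)}<w_j$, which is impossible, and \eqref{eq:initial} follows.

Fix generic values of the variables other than $k_j$. In $\chi(i_a,z_b)$, the residues at points other than $k_j$ are regular at $k_j=0$. The residue at $k_j$ is the product of
\begin{equation}\label{eq:rankone}
\prod_{l>i_a}\Bigl(1-\frac{k_{\pi(l)}}{k_j}\Bigr)\qquad\text{and}\qquad
\one\{j\ge z_b\}\prod_{j'\ge z_b,\ j'\ne j}\Bigl(1-\frac{k_{j'}}{k_j}\Bigr)^{-1}.
\end{equation}
The first factor is zero unless $i\le i_a$, and then its pole at $k_j=0$ has order $n-i_a\le n-i$. The second factor vanishes at $k_j=0$ to order at least $n-j$. So the product has a pole of order at most $j-i$. As a matrix in $(a,b)$ it has rank at most one. Hence $\det[\chi(i_a,z_b)]$ also has a pole of order at most $j-i$, and $p_j\ge0$.

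\emph{The martingale.} Let $\mathbf Z=(Z_{i_1},\dots,Z_{i_r})$ and consider $U(t-s,X(s),\mathbf Z(s))$ for $0\le s\le t$. Once two coordinates of $\mathbf Z$ agree, this process is zero from then on.

A jump of $\mathbf Z$, including one at time $0$, is a succession of unit moves from $l$ to $l+1$ with $X_l=X_{l+1}$. By \eqref{eq:bc2}, these moves do not change $U$ while the coordinates are distinct. If two coordinates come to agree, then $U$ is zero at that stage and also at the end of the jump. So the process has no jumps, and it starts at $U(t,h,\mathbf i)$.

Between jumps, Lemma~\ref{lem:interface} shows that $X_l=X_{l+1}$ only when no interface is at $l$. So all $d\ell$ terms in It\^o's formula vanish by \eqref{eq:bc1}. The process is therefore a local martingale, and it is a martingale because $\sup_{s\le t}|X(s)|$ has Gaussian tails. Its mean at $s=t$ is the left side of the proposition, by \eqref{eq:initial}.
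\end{proof}

\subsection{Integrating out the positions}

Fix $d\ge2$, starting points $\iota_1<\dots<\iota_{d-1}$ for the interfaces, and indices $0=\mu_0<\mu_1<\dots<\mu_d=n$. Given thresholds $\tau\in\mathbb W$, put
\[
Y_b=\max_{\mu_{b-1}<j\le\mu_b}(X_j(t)-\tau_j),\qquad 1\le b\le d,
\]
and let $z_b^*$ be the almost surely unique maximizer. Define the event
\[
\cE=\{Y_1\le0\}\cap\{Z_{\iota_{b-1}}(t)\ge z_b^*\ \text{ for } 2\le b\le d\}.
\]
We abbreviate
\[
\langle\Phi\rangle=q_t\bigl[\Phi/(k_1\cdots k_n)\bigr](h,\tau),
\]
so that $\langle k_j\Phi\rangle=\partial_{\tau_j}\langle\Phi\rangle$.

\begin{proposition}\label{prop:density}
On $\cE$, the vector $(Y_2,\dots,Y_d)$ has a density whose value at $0$ is
\begin{equation}\label{eq:density}
\Bigl\langle\det\Bigl[\psi(\iota_a,\mu_b)-\sum_{\mu_b<j\le\mu_a}k_j\Bigr]_{a,b=1}^{d-1}\Bigr\rangle .
\end{equation}
Its value at $(\eta_2,\dots,\eta_d)$ is obtained by adding $\eta_b$ to $\tau_j$ for $\mu_{b-1}<j\le\mu_b$, as long as the new thresholds lie in $\mathbb W$.
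\end{proposition}

\begin{proof}
Fix $z_b\in(\mu_b,\mu_{b+1}]$ for $1\le b<d$. We use the following identity for ordered points, which also underlies Warren's formula for coalescing Brownian motions \cite{War}:
\[
\prod_{a=1}^{d-1}\one\{Z_{\iota_a}\ge z_a\}=\det\bigl[\one\{Z_{\iota_a}\ge z_b\}-\one\{a>b\}\bigr]_{a,b=1}^{d-1}.
\]
To check it, take a permutation $\varsigma\ne\mathrm{id}$. Let $a$ be the smallest index that it moves, and let $a'=\varsigma^{-1}(a)>a$. If its term were nonzero, we would have $Z_{\iota_a}\ge z_{\varsigma(a)}>z_a>Z_{\iota_{a'}}$, which contradicts the ordering of the interfaces.

Expand this determinant into minors and apply Proposition~\ref{prop:law} to each. On the event that $Z_{\iota_a}(t)\ge z_a$ for all $a$, the density of $X(t)$ is thus $q_t[\Phi](h,w)$, where $\Phi=\det[\chi(\iota_a,z_b)-\one\{a>b\}]$.

Set $w_{z_b}=\tau_{z_b}$ for each $b$. Integrate every other $w_j$ over $[w_{j-1},\tau_j]$, with $w_0=-\infty$, in decreasing order of $j$. Since $\tau\in\mathbb W$, this covers the region $\{w\in\mathbb W:w_j\le\tau_j\text{ for all }j\}$ with the $w_{z_b}$ fixed. The upper limit replaces $k_j^je^{k_jw_j}$ by $k_j^{j-1}e^{k_j\tau_j}$. For $j>1$, the lower limit produces the factor
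\[
(k_{j-1}k_j)^{j-1}e^{(k_{j-1}+k_j)w_{j-1}},
\]
which is symmetric in $k_{j-1},k_j$. Since $j$ is not one of the $z_b$, the function $\mathcal D\Phi$ is antisymmetric in these two variables, so this term integrates to zero. For $j=1$ the lower limit vanishes because $\re k_1>0$. The result is
\[
\bigl\langle\det\bigl[k_{z_b}\bigl(\chi(\iota_a,z_b)-\one\{a>b\}\bigr)\bigr]\bigr\rangle .
\]
Sum over all choices of the $z_b$, and add to each column all the columns to its right. By \eqref{eq:telescope}, this gives \eqref{eq:density}. The same computation with shifted thresholds gives the density at other points.
\end{proof}

\subsection{A determinantal form}

By expanding \eqref{eq:density}, it remains to compute $\langle\cdot\rangle$ for the minors of the matrix $[\psi(\iota_a,\mu_b)]$. Let $\mathbf a=(a_1,\dots,a_r)$ and $\mathbf b=(b_1,\dots,b_r)$ have entries in $\{1,\dots,d-1\}$, and fix $0<\varrho_0<\varrho_1<\dots<\varrho_r$. For $u_s\in(\varrho_s)$ put
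\begin{align}
\mathsf m_{ij}(k)&=k^{j-i-1}e^{tk^2/2-k(\tau_j-h_i)}\prod_{s=1}^r\Bigl(1-\frac k{u_s}\Bigr)^{\one\{i>\iota_{a_s}\}-\one\{j>\mu_{b_s}\}},\notag\\
\Lambda_\eps F&=\int_{(\varrho_0)}F(k)\dz k+\sum_{s=1}^r\eps_s\Res_{k=u_s}F(k),\label{eq:Lambda}
\end{align}
and
\begin{equation}\label{eq:Vn}
V^{(n)}_{\mathbf a,\mathbf b}=\int\partial_{\eps_1}\cdots\partial_{\eps_r}\det\Bigl[\Res_{k=0}\mathsf m_{ij}-\Lambda_\eps\mathsf m_{ij}\Bigr]_{i,j=1}^n\Big|_{\eps=0}\ \prod_{s=1}^r\dz{u_s}.
\end{equation}

\begin{proposition}\label{prop:det}
With $\mathbf a\circ\varsigma=(a_{\varsigma(1)},\dots,a_{\varsigma(r)})$, we have
\[
\bigl\langle\det[\psi(\iota_{a_s},\mu_{b_{s'}})]_{s,s'=1}^r\bigr\rangle=\sum_{\varsigma\in S_r}\sgn(\varsigma)\,V^{(n)}_{\mathbf a\circ\varsigma,\mathbf b}.
\]
\end{proposition}

\begin{proof}
Let $\Delta_\varsigma$ be the determinant in \eqref{eq:Delta} with $i_s=\iota_{a_{\varsigma(s)}}$, and let $\Delta^*=\sum_\varsigma\sgn(\varsigma)\Delta_\varsigma$. Write each $\psi$ as a sum of residues at $u_s=k_{j_s}$, where $j_s>\mu_{b_s}$. The choice $(j_1,\dots,j_r)$ contributes the integrand
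\begin{equation}\label{eq:term}
\Delta^*(k;u)\ \prod_{j=1}^nk_j^{j-1}e^{tk_j^2/2+k_j\tau_j}\ \prod_{s=1}^r\Bigl(u_s\prod_{j>\mu_{b_s},\ j\ne j_s}\Bigl(1-\frac{k_j}{u_s}\Bigr)^{-1}\Bigr),\qquad u_s=k_{j_s}.
\end{equation}
The function $\Delta^*$ is antisymmetric in $k$ and also in $u$. So \eqref{eq:term} vanishes unless the $j_s$ are distinct. It also has no poles on the diagonals $k_j=k_{j'}$. Indeed, such a pole can be double only if both indices are among the $j_s$, and in that case $\Delta^*$ vanishes to second order.

Nor does \eqref{eq:term} have a pole at $k_{j_s}=0$. Consider the term of $\Delta_\varsigma$ that matches column $j=j_s$ with row $i$. The explicit power of $k_j$, including the factor $u_s$, is $j-i$. By the count following \eqref{eq:rankone}, the factors $(1-k_{j'}/u_s)^{\pm1}$ together have a pole of order at most $j-i$. All other factors are regular at $k_j=0$.

The integrand has Gaussian decay in vertical strips. We may therefore move each $k_{j_s}$ to the line $(-\varrho_s)$ and rename it $u_s$. The contours are now disjoint, so the terms of $\Delta^*$ can be integrated separately.

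Integrating over the remaining $k_j$ gives a determinant. Let $\mathsf m^+_{ij}$ be $\mathsf m_{ij}$, for the list $\mathbf a\circ\varsigma$, with the sign of $\tau_j-h_i$ reversed. Column $j_s$ of the determinant has entries $-\Res_{k=u_s}\mathsf m^+_{ij_s}$, and the other columns have entries $\int_{(1)}\mathsf m^+_{ij}\dz k$. By multilinearity, the sum over distinct $j_1,\dots,j_r$ is the coefficient of $\eps_1\cdots\eps_r$ in
\[
\det\Bigl[\int_{(1)}\mathsf m_{ij}^+\dz k-\sum_s\eps_s\Res_{k=u_s}\mathsf m_{ij}^+\Bigr].
\]
Finally, substitute $(k,u)\mapsto(-k,-u)$. The $(i,j)$ entry becomes
\[
(-1)^{j-i}\Bigl(-\int_{(-1)}\mathsf m_{ij}\dz k-\sum_s\eps_s\Res_{k=u_s}\mathsf m_{ij}\Bigr)=(-1)^{j-i}\Bigl(\Res_{k=0}\mathsf m_{ij}-\Lambda_\eps\mathsf m_{ij}\Bigr),
\]
and the signs cancel in the determinant.
\end{proof}

\section{Exact formulas for the Airy sheet}\label{sec:main}

\subsection{Settings and notation}\label{sub:settings}

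Fix sources $x_1<\dots<x_p$ and sinks $y_1<\dots<y_q$. Split their index sets, from left to right, into $d\ge2$ nonempty intervals $I_1,\dots,I_d$ and $J_1,\dots,J_d$. For weights $f\in\R^p$ and $g\in\R^q$, let
\[
M_{ab}=\max_{i\in I_a,\ j\in J_b}\bigl(f_i+\cS(x_i,y_j)+g_j\bigr).
\]
For $c\in\R^d$, we write $f+c$ for the weights $f_i+c_a$, $i\in I_a$, and $g-c$ for the weights $g_j-c_b$, $j\in J_b$. Put $\sigma=1+\max_i|x_i|+\max_j|y_j|$.

For an ordered list of functions $(\theta_1,\dots,\theta_p)$, define
\begin{equation}\label{eq:H}
H_{(\theta_1,\dots,\theta_p)}(\xi,k)=\sum_{l=1}^p(-1)^{l-1}\sum_{i_1<\dots<i_l}\int\prod_{e=1}^l\frac{\theta_{i_e}(\zeta_{e-1})}{\theta_{i_e}(\zeta_e)\,(\zeta_{e-1}-\zeta_e)}\ \prod_{e=1}^{l-1}\dz{\zeta_e}.
\end{equation}
Here $\zeta_0=k$, $\zeta_l=\xi$, and $\zeta_e$ runs over the line $\re\zeta_e=1/(e+1)$ for $1\le e<l$.

Let $\mathbf a=(a_1,\dots,a_r)$ and $\mathbf b=(b_1<\dots<b_r)$ have entries in $\{1,\dots,d-1\}$, and let $u_s\in(\sigma+s)$. For $i\in I_a$ and $j\in J_b$, put
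\begin{gather*}
\theta_i(z)=e^{x_iz^2+f_iz}\prod_{s:\,a_s<a}(u_s-z),\qquad
\tilde\theta_j(z)=e^{-y_jz^2+g_jz}\prod_{s:\,b_s\ge b}(u_s-z),\\
\Psi(z)=e^{z^3/3}\prod_{s=1}^r(u_s-z)^{-1}.
\end{gather*}
Set $H=H_{(\theta_1,\dots,\theta_p)}$ and $\tilde H=H_{(\tilde\theta_q,\dots,\tilde\theta_1)}$. With $\Lambda_\eps$ as in \eqref{eq:Lambda}, taking $\varrho_0=\sigma$ and acting in the variable $k$, define
\begin{align}
K_\eps(\xi,\xi')&=\frac1{\Psi(\xi)}\,\Lambda_\eps\bigl[\Psi(k)\,H(\xi,k)\,\tilde H(\xi',k)\bigr],\label{eq:K}\\
V_{\mathbf a,\mathbf b}(f,g)&=\int\partial_{\eps_1}\cdots\partial_{\eps_r}\det(I-K_\eps)_{(-\sigma)}\Big|_{\eps=0}\ \prod_{s=1}^r\dz{u_s}.\notag
\end{align}
The estimates in Subsection~\ref{sub:limit} show that the series and integrals converge absolutely, and that $V_{\mathbf a,\mathbf b}$ is smooth. Finally, let
\begin{equation}\label{eq:rho}
\rho(f,g)=\det\bigl[\cV_{ab}+D_{ab}\bigr]_{a,b=1}^{d-1},\qquad
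D_{ab}=\sum_{b<e\le a}\ \sum_{j\in J_e}\frac{\partial}{\partial g_j}.
\end{equation}
The determinant is to be expanded as a polynomial in commuting symbols. In each monomial, the product $\cV_{a_1b_1}\cdots\cV_{a_rb_r}$ with $b_1<\dots<b_r$ stands for the function $V_{\mathbf a,\mathbf b}$, and the operators $D_{ab}$ are applied to this function. For example, $\rho=V_{(1),(1)}$ when $d=2$. When $d=3$,
\[
\rho=V_{(1,2),(1,2)}-V_{(2,1),(1,2)}-D_{21}V_{(1),(2)}.
\]

We will use the following observation. Multiply all $\theta_i$ by a function $\varphi$, multiply all $\tilde\theta_j$ by a function $\tilde\varphi$, and divide $\Psi$ by $\varphi\tilde\varphi$. This multiplies the kernel \eqref{eq:K} by $\tilde\varphi(\xi)/\tilde\varphi(\xi')$, so it does not change the Fredholm determinant. Multiplying a single $\theta_i$ or $\tilde\theta_j$, or $\Psi$, by a constant has no effect at all.

\begin{theorem}\label{thm:main}
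Define $C_1=0$ and, recursively, $C_b=\max_{a<b}(C_a+M_{ab})$. On the event that $M_{aa}\le0$ for all $a$, the vector $(C_2,\dots,C_d)$ has density $\rho(f+c,g-c)$, where $c=(0,c_2,\dots,c_d)$. In particular,
\[
\PP(M_{11}\le0,\dots,M_{dd}\le0)=\int_{\R^{d-1}}\rho(f+c,g-c)\,dc_2\cdots dc_d .
\]
\end{theorem}

\subsection{The scaling limit}\label{sub:limit}

We first identify $\rho$ as a density. Let $Y_b=\max_aM_{ab}$, and let $\cE$ be the event that $Y_1\le0$ and $Y_b=\max_{a<b}M_{ab}$ for all $b\ge2$. Call $(f,g)$ \emph{generic} if, almost surely, $M_{ab}\ne M_{a'b}$ for all $b$ and all $a\ne a'$.

\begin{proposition}\label{prop:limit}
Let $(f,g)$ be generic. For $\phi\in C_c(\R^{d-1})$, and with $\eta=(0,\eta_2,\dots,\eta_d)$,
\[
\EE\bigl[\phi(Y_2,\dots,Y_d);\,\cE\bigr]=\int\phi(\eta_2,\dots,\eta_d)\,\rho(f,g-\eta)\,d\eta_2\cdots d\eta_d .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the approximating model.} Let $N$ be large, $\hat x_i=\lfloor2x_iN^{2/3}\rfloor$ and $\hat y_j=\lfloor2y_jN^{2/3}\rfloor$. Take Brownian lines indexed by the integers, and put
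\[
\cS_N(x_i,y_j)=N^{-1/3}\bigl(L_N(\hat x_i+1,\,N+\hat y_j)-2N-\hat y_j+\hat x_i\bigr).
\]

We recall \cite[Theorem~1.5]{DOV}. Consider the Brownian last passage value from time $s+2xN^{-1/3}$ on line $\lfloor sN\rfloor$ to time $t+2yN^{-1/3}$ on line $\lfloor tN\rfloor$. Subtract $2(t-s)N^{1/2}+2(y-x)N^{1/6}$ and multiply by $N^{1/6}$. The result converges in law, uniformly on compact sets, to the directed landscape $\mathcal L(x,s;y,t)$, and $\mathcal L(\cdot,0;\cdot,1)$ is the Airy sheet.

After Brownian scaling, our endpoints correspond to $(x,s)\to(-x_i,0)$ and $(y,t)\to(-y_j,1)$. By reflection symmetry, the array $(\cS_N(x_i,y_j))$ therefore converges in law to $(\cS(x_i,y_j))$.

Apply Section~\ref{sec:prelim} with $t=N$ to the lines $\hat x_1+1,\dots,N+\hat y_q$, so that $n=N+\hat y_q-\hat x_1$. Choose
\begin{align*}
h&=\hat x_i+f_iN^{1/3}&&\text{on the lines in }(\hat x_i,\hat x_{i+1}],\\
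\tau&=2N+\hat y_j-g_jN^{1/3}&&\text{on the lines in }(N+\hat y_{j-1},N+\hat y_j].
\end{align*}
The last source block extends to the top line, and the first sink block extends to the bottom line. Let $\iota_a$ be the last line in the blocks of $I_a$, and let $\mu_b$ be the last line in the blocks of $J_b$. For $(f,g)$ in a compact set and $N$ large, both $h$ and $\tau$ are nondecreasing.

The value $L_N(i,j)$ is nonincreasing in $i$ and nondecreasing in $j$. Hence the variables $Y_b$ of Proposition~\ref{prop:density} are $N^{1/3}$ times the present $Y_b$, computed for $\cS_N$. By Lemma~\ref{lem:interface}, the two events $\cE$ also agree.

The weights are generic and each $\cS(x_i,y_j)$ has a continuous law. So the limit law does not charge the boundary of $\cE$, and the left side of the proposition is the limit of its analogue for $\cS_N$. Also, $-\sum_{\mu_b<j\le\mu_a}\partial_{\tau_j}=N^{-1/3}D_{ab}$. By Propositions~\ref{prop:density} and~\ref{prop:det}, it remains to prove that
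\begin{equation}\label{eq:goal}
N^{r/3}\,V^{(n)}_{\mathbf a,\mathbf b}\longrightarrow V_{\mathbf a,\mathbf b}
\end{equation}
locally uniformly in $(f,g)$, together with all derivatives in $g$.

\emph{Step 2: a Fredholm determinant.} Take $\varrho_s=1+(\sigma+s)N^{-1/3}$ in \eqref{eq:Vn}. The matrix $[\Res_{k=0}\mathsf m_{ij}]$ is lower triangular with unit diagonal. After reversing the order of the columns, $\mathsf m_{ij}$ has the form $\Psi v_i\tilde v_j$ of Lemma~\ref{lem:fredholm}. There is one block of rows for each source and one block of columns for each sink, and
\[
\Psi(k)=k^ne^{Nk^2/2}\prod_s(1-k/u_s)^{-1}.
\]
So the determinant in \eqref{eq:Vn} is a Fredholm determinant on the circle $|\xi|=\varrho:=1-\sigma N^{-1/3}$, with a kernel of the form \eqref{eq:K}.

By the observation preceding Theorem~\ref{thm:main}, we may take the functions in this kernel to be constant multiples of
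\[
\theta^N_i(k)=(e^k/k)^{\hat x_i}e^{f_iN^{1/3}k},\qquad
\tilde\theta^N_j(k)=(e^k/k)^{-\hat y_j}e^{g_jN^{1/3}k},\qquad
\Psi^N(k)=k^Ne^{Nk^2/2-2Nk},
\]
multiplied by the same factors $(u_s-k)^{\pm1}$ as in Subsection~\ref{sub:settings}. We normalize these three functions to equal $1$ at $k=1$.

In Lemma~\ref{lem:fredholm} the variables $\zeta_e$ run over nested circles. For $i<i'$, the ratio $\theta^N_{i'}/\theta^N_i$ is a large negative power of $\zeta$ times an exponential that is bounded on left half-planes. The same holds for consecutive functions in a chain of sinks. So we may open these circles, outermost first, into the lines $\re\zeta_e=1+N^{-1/3}/(e+1)$.

Now substitute $1+zN^{-1/3}$ for every variable. The Cauchy factors absorb the Jacobians of $k$, $\xi$ and the $\zeta_e$. The Jacobians of the $u_s$ cancel the factor $N^{r/3}$ in \eqref{eq:goal}. The vertical lines become those of Subsection~\ref{sub:settings}, and the circle converges to $(-\sigma)$. By Taylor expansion, locally uniformly,
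\[
\theta^N_i\to e^{x_iz^2+f_iz},\qquad \tilde\theta^N_j\to e^{-y_jz^2+g_jz},\qquad \Psi^N\to e^{z^3/3}.
\]
Thus all integrands converge pointwise.

\emph{Step 3: domination.} Constants below are uniform in large $N$, in the $u_s$, and in $(f,g)$ in a compact set.

On the line $k=\varrho_s+\ii yN^{-1/3}$, the inequality $\log(1+x)\le x$ gives
\begin{equation}\label{eq:b1}
|\Psi^N\theta^N_i\tilde\theta^N_j|(k)\le C\exp\Bigl(\frac{y^2}{2N^{2/3}}\Bigl(\frac{N-\hat x_i+\hat y_j}{\varrho_s^2}-N\Bigr)\Bigr)\le Ce^{-y^2/2}.
\end{equation}
The last step holds because the exponent is $-(\sigma+s+x_i-y_j+o(1))y^2$.

On a $\zeta$-line, with $y$ the rescaled imaginary part, we have for $i<i'$ and any fixed $l$ that
\begin{equation}\label{eq:b2}
|\theta^N_{i'}/\theta^N_i|\le C\bigl(1+\tfrac12y^2N^{-2/3}\bigr)^{-(\hat x_{i'}-\hat x_i)/2}\le C_l(1+y^2)^{-l}.
\end{equation}
The same bound holds for the sinks.

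On the circle $\xi=\varrho e^{\ii\vartheta}$,
\[
\log\frac{|\Psi^N(\xi)|}{\Psi^N(\varrho)}=N\varrho(1-\cos\vartheta)\bigl(2-\varrho(1+\cos\vartheta)\bigr)\ge2\sigma\varrho N^{2/3}(1-\cos\vartheta).
\]
Also
\[
\log\frac{|\theta^N_i(\xi)|}{\theta^N_i(\varrho)}=-\varrho(\hat x_i+f_iN^{1/3})(1-\cos\vartheta),
\]
and similarly for $\tilde\theta_j^N$. By the choice of $\sigma$, it follows that
\begin{equation}\label{eq:b3}
|\Psi^N\theta^N_i\tilde\theta^N_j|^{-1}(\xi)\le C\exp\bigl(-N^{2/3}(1-\cos\vartheta)\bigr)\qquad\text{for all } i,j.
\end{equation}
This is a Gaussian bound in the rescaled variable.

It remains to account for the rational factors, in the rescaled variables. The Cauchy factors are bounded, because distinct contours are a fixed distance apart. Each $u_s$ otherwise appears in ratios $(u_s-z)/(u_s-z')$, which are at most $1+C|z-z'|$ in modulus. The only exception is the residue at $k=u_s$. It contains one further factor $u_s-\xi$, and it also contains the Gaussian factor \eqref{eq:b1} in $\im u_s$. All these polynomial factors are absorbed by \eqref{eq:b1}--\eqref{eq:b3}.

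Consequently, whenever $|\eps_s|\le e^{(\im u_s)^2/4}$ for all $s$, the rescaled kernel is bounded by a product $F(\xi)\tilde F(\xi')$ with $F(\xi)\tilde F(\xi)\le Ce^{-c|\xi|^2}$. Hadamard's inequality then dominates the Fredholm series. Cauchy's estimate in $\eps$ bounds the derivative $\partial_{\eps_1}\cdots\partial_{\eps_r}$ at $0$ by $C\prod_se^{-(\im u_s)^2/4}$. Dominated convergence gives \eqref{eq:goal}. A derivative in $f$ or $g$ only inserts further polynomial factors, so derivatives converge as well.
\end{proof}

\subsection{Removing the off-diagonal constraints}

Proposition~\ref{prop:limit} concerns an event that constrains every $M_{ab}$. The next lemma shows that, for the right choice of shifts, the constraints below the diagonal follow from those on it.

\begin{lemma}\label{lem:monge}
If $M_{aa}<0$ for all $a$, then $C_a+M_{ab}<C_b$ for all $a\ge b$.
\end{lemma}

\begin{proof}
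Fix $b$ and induct on $a$. The case $a=b$ is the hypothesis. For $a>b$, choose $a'<a$ with $C_a=C_{a'}+M_{a'a}$. Applying \eqref{eq:quad} to the maximizers in $M_{a'a}$ and $M_{ab}$ gives $M_{a'a}+M_{ab}\le M_{a'b}+M_{aa}$. Hence
\[
C_a+M_{ab}\le C_{a'}+M_{a'b}+M_{aa}<C_{a'}+M_{a'b}\le C_b .
\]
The last step is the definition of $C_b$ if $a'<b$, and the induction hypothesis if $a'\ge b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $c=(0,c_2,\dots,c_d)$, put $\eta_1(c)=0$ and
\[
\eta_b(c)=\max_{a<b}(c_a+M_{ab})-c_b,\qquad b\ge2.
\]
For the weights $(f+c,g-c)$, the event $\cE$ is
\[
\cE(c)=\{c_a+M_{ab}\le c_b+\eta_b(c)\ \text{ for all } a\ge b\},
\]
and on this event $Y_b=\eta_b(c)$ for $b\ge2$. By Fubini's theorem, these weights are generic for almost every $c$.

Let $\kappa\in C_c(\R^{d-1})$, and let $\phi_\delta$ be continuous probability densities supported in $[-\delta,\delta]^{d-1}$. We omit the zero first coordinate from their arguments. By Proposition~\ref{prop:limit} and the continuity of $\rho$,
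\begin{equation}\label{eq:approx}
\lim_{\delta\to0}\EE\int\kappa(c)\,\phi_\delta(\eta(c))\,\one_{\cE(c)}\,dc=\int\kappa(c)\,\rho(f+c,g-c)\,dc.
\end{equation}

The map $c\mapsto\eta(c)$ is triangular, with $\eta_b+c_b$ a continuous function of $c_1,\dots,c_{b-1}$. So it is a measure-preserving homeomorphism of $\R^{d-1}$. Its inverse $c(\eta)$ satisfies $c(0)=(C_1,\dots,C_d)$. The integral inside the expectation equals
\[
\int\phi_\delta(\eta)\,\kappa(c(\eta))\,\one_{\cE(c(\eta))}\,d\eta .
\]
If all $M_{aa}$ are negative, then Lemma~\ref{lem:monge} shows that $\cE(c(\eta))$ holds for all small $\eta$. If some $M_{aa}$ is positive, then $\cE(c(\eta))$ fails for all small $\eta$, since it requires $M_{aa}\le\eta_a$. Almost surely no $M_{aa}$ is zero. By bounded convergence, the left side of \eqref{eq:approx} is therefore
\[
\EE\bigl[\kappa(C_2,\dots,C_d);\ M_{aa}\le0\text{ for all }a\bigr].
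\]
This identifies the density. It is nonnegative, and integrating it over $\R^{d-1}$ gives the last statement.
\end{proof}

\subsection{Proofs of the introductory formulations}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Apply Theorem~\ref{thm:main} with $I_a=J_a=\{a\}$, $f=0$ and $g=-\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Apply Theorem~\ref{thm:main} with $x=(0,\alpha)$, $y=(-\beta,0)$, $f=(0,-\lambda_2)$ and $g=(-\lambda_1,0)$. Then $C_2=\cS(0,0)$ and $\rho=V_{(1),(1)}$. Write $c$ for $c_2$, and move the factor $e^{-cz}$ from the sink functions to $\Psi$. We obtain $\Psi(z)=W(z)/(u-z)$, and both lists in \eqref{eq:H} take the form
\[
\bigl(1,\ (u-z)\,\omega(z)\bigr).
\]
Here $\omega(z)=e^{\alpha z^2+(c-\lambda_2)z}$ for the sources and $\omega(z)=e^{\beta z^2+(c-\lambda_1)z}$ for the sinks.

For $\omega(z)=e^{\alpha z^2+\gamma z}$ and $\re\xi<\re\zeta<\re k$, Gaussian integration gives
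\[
\int\frac{\omega(\zeta)}{\zeta-\xi}\dz\zeta=\omega(\xi)\bigl(1-G_{\alpha,\gamma}(\xi)\bigr),\qquad
\int\frac{\omega(\zeta)}{k-\zeta}\dz\zeta=\omega(k)\,G_{\alpha,\gamma}(k).
\]
Combining these with
\[
\frac{u-\zeta}{(k-\zeta)(\zeta-\xi)}=\frac1{k-\xi}\Bigl(\frac{u-k}{k-\zeta}+\frac{u-\xi}{\zeta-\xi}\Bigr)
\]
shows that \eqref{eq:H} equals $H_{\alpha,\gamma}(\xi,k)$.

Since $H_{\alpha,\gamma}(\xi,u)=G_{\alpha,\gamma}(\xi)/(u-\xi)$, the kernel \eqref{eq:K} is $K_{c,u}-\eps Q_{c,u}$. The kernel $Q_{c,u}$ has rank one, so the Fredholm determinant is affine in $\eps$. Its derivative is therefore the difference of its values at $\eps=1$ and $\eps=0$.
\end{proof}

\begin{remark}
The following formal check is not used in the proofs. Set $\lambda_1=\lambda_2=\infty$ in Theorem~\ref{thm:two}, so that $G=1$ and $H=1/(k-\xi)$. Let $K_c$ be the kernel $K_{c,u}$ with $(u-\xi)/(u-k)$ replaced by $1$. Then $\det(I-K_c)$ is the GUE Tracy--Widom distribution function. The kernels $K_{c,u}-K_c$ and $Q_{c,u}$ have the same one-dimensional range, and $\int Q_{c,u}\dz u=-\partial_cK_c$. So the inner integral reduces to $\partial_c\det(I-K_c)$, which is the density of $\cS(0,0)$.
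\end{remark}

\appendix
\section{From block determinants to Fredholm determinants}\label{app}

Fix $0<\varrho<\varrho_0$ and integers $0=n_1<\dots<n_p<n_{p+1}=n$. Let $\theta_1,\dots,\theta_p$ be functions such that each $k^{n_l}\theta_l(k)$ is entire and has no zeros in the disc $|k|\le\varrho_0$. Put
\[
v_i(k)=k^{n_l-i}\theta_l(k)\qquad\text{for } n_l<i\le n_{l+1}.
\]
For $|\xi|\le\varrho$ and $|k|\ge\varrho_0$, define $H(\xi,k)$ by \eqref{eq:H}, with the lines replaced by counterclockwise circles $\varrho_0>|\zeta_1|>|\zeta_2|>\dots>\varrho$. Define $\tilde v_1,\dots,\tilde v_n$ and $\tilde H$ in the same way from a second list, which may have different blocks.

Let $\Psi$ be meromorphic, with $k^{-n}\Psi(k)$ holomorphic and nonzero on $|k|\le\varrho_0$. Let $\Lambda$ be a functional of the form \eqref{eq:Lambda}. Assume that $\Psi$ has Gaussian decay on $(\varrho_0)$ and that the functions in the two lists grow at most polynomially there.

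\begin{lemma}\label{lem:fredholm}
Let $\mathsf R_{ij}=\Res_{k=0}\Psi v_i\tilde v_j$ and $\mathsf E_{ij}=\Lambda(\Psi v_i\tilde v_j)$. Then $\mathsf R$ is invertible and
\[
\frac{\det(\mathsf R-\mathsf E)}{\det\mathsf R}=\det(I-K)_{|\xi|=\varrho},\qquad
K(\xi,\xi')=\frac{\Lambda\bigl[\Psi(k)H(\xi,k)\tilde H(\xi',k)\bigr]}{\Psi(\xi)}.
\]
\end{lemma}

\begin{proof}
The function $v_i$ has a pole of order exactly $i$ at $0$. So for $1\le l\le n$ there is a unique element $v_l^\circ$ of the span of $v_1,\dots,v_n$ whose principal part at $0$ is $k^{-l}$. Define $\tilde v_l^\circ$ similarly.

The ratio of determinants is unchanged when we pass to these bases. Since $\Psi$ vanishes to order $n$ at $0$, only principal parts contribute to $\mathsf R$. So in the new bases
\[
\mathsf R_{ll'}=\Res_{k=0}k^{-l-l'}\Psi(k),\qquad
(\mathsf R^{-1})_{ll'}=\Res_{\xi=0}\frac{\xi^{l+l'-2}}{\Psi(\xi)}.
\]
The second formula is checked by multiplying the Taylor series of $k^{-n}\Psi$ and of its reciprocal. The identity $\det(I-AB)=\det(I-BA)$ now gives $\det(I-\mathsf R^{-1}\mathsf E)=\det(I-K^\circ)_{|\xi|=\varrho}$. Here $K^\circ$ is defined like $K$, with $H$ and $\tilde H$ replaced by
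\[
\sum_{l=1}^n\xi^{l-1}v_l^\circ(k)\qquad\text{and}\qquad\sum_{l=1}^n(\xi')^{l-1}\tilde v_l^\circ(k).
\]

Both kernels are $\xi^{-n}$ times a function that is holomorphic in each variable on the disc of radius $\varrho$. In every term of the Fredholm series, each variable is integrated against a pole of order at most $n$. So the determinant depends only on the Taylor coefficients of that function of degree less than $n$ in each variable. It therefore suffices to show that the coefficient of $\xi^{l-1}$ in $H(\xi,k)$ is $v_l^\circ(k)$ for $l\le n$. The argument for $\tilde H$ is the same.

Write $[\,\cdot\,]_-$ for the principal part at $0$, and define
\[
P_m\varphi(k)=\theta_m(k)\,[\varphi/\theta_m]_-(k)=\oint\frac{\theta_m(k)}{\theta_m(\zeta)}\,\frac{\varphi(\zeta)}{k-\zeta}\dz\zeta,\qquad|\zeta|<|k|.
\]
Let
\[
P=1-(1-P_1)(1-P_2)\cdots(1-P_p).
\]
Expand this product and apply it to $\varphi(\zeta)=(\zeta-\xi)^{-1}=\sum_{l\ge1}\xi^{l-1}\zeta^{-l}$. The innermost integral in each term is the residue at $\zeta=\xi$, and the result is exactly \eqref{eq:H}. So the coefficient of $\xi^{l-1}$ in $H$ is $Pk^{-l}$.

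If $\varphi$ has a pole of order at most $n_{m+1}$ at $0$, then $P_m\varphi$ lies in the span of the $v_i$ with $n_m<i\le n_{m+1}$. Moreover, $(1-P_m)\varphi$ has a pole of order at most $n_m$. Start from $\varphi=k^{-l}$ with $l\le n$, and apply this for $m=p,p-1,\dots,1$. We find that $Pk^{-l}$ lies in the span of the $v_i$, and that $k^{-l}-Pk^{-l}$ is holomorphic at $0$. Hence $Pk^{-l}=v_l^\circ$.
\end{proof}

\end{document}
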